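\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\U}{\mathbb U}
\newcommand{\C}{\mathbb C}
\newcommand{\KK}{\mathcal K}

\begin{document}

\title{Distance to the boundary and Mori's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{30C62, 30C75}
\keywords{Quasiconformal mappings, Mori's conjecture, Distance function,
Hyperbolic metric}

\begin{abstract}
We prove Mori's conjecture: every $K$-quasiconformal mapping $f$ of the unit
disk onto itself with $f(0)=0$ satisfies
$|f(z)-f(w)|\le 16^{1-1/K}|z-w|^{1/K}$. The constant is best possible for each
$K$. We also find the exact modulus of continuity of this class at small
distances. The proof compares the motion of $|z-w|$ along a quasiconformal
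deformation with the motion of the distances from $z$ and $w$ to the boundary.
\end{abstract}
\maketitle

\section{Introduction and statement of the main result}

Let $K\ge1$. A sense-preserving homeomorphism $f$ between plane domains is
$K$-quasiconformal ($K$-q.c.) if it is absolutely continuous on lines and
\[
|f_{\bar z}|\le \frac{K-1}{K+1}\,|f_z|\quad\text{a.e.}
\]
We write $\U$ for the unit disk, and $Q_K$ for the class of $K$-q.c. mappings of
$\U$ onto itself that fix the origin. Put $z^*=1/\bar z$. The rule
$f(z^*)=f(z)^*$ extends each $f\in Q_K$ to a $K$-q.c. mapping of $\C$. The
modulus of continuity of the class is
\[
\omega_K(t)=\sup\{|f(z)-f(w)|:\ f\in Q_K,\ z,w\in\overline\U,\ |z-w|\le t\}.
\]

If $f\in Q_K$ is harmonic, then it is bi-Lipschitz by a theorem of Pavlovi\'c
\cite{MP}. Kalaj \cite{K} used the distance function to extend this to image
domains with $C^{1,1}$ boundary, and Bo\v zin and Mateljevi\'c \cite{BM}
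treated $C^{1,\alpha}$ boundaries. For recent progress in three-space see
\cite{KZ}. The Lipschitz estimates in this theory (see \cite{MP,Kmz}) start
from the following global estimate, which holds without harmonicity.

\begin{proposition}[Mori \cite{Mori}]\label{mori}
We have $\omega_K(t)\le16\,t^{1/K}$, and $16$ cannot be replaced by a smaller
number independent of $K$.
\end{proposition}

Let $M(K)$ be the least number such that $\omega_K(t)\le M(K)t^{1/K}$ for all
$t$. Examples show that $M(K)\ge16^{1-1/K}$. The assertion that
\[
M(K)=16^{1-1/K}
\]
goes back to the book of Lehto and Virtanen \cite[Ch.~II, \S3]{LV} and is known
as Mori's conjecture; see \cite{AVV,BV} for its history. Two special cases are
classical. When $w=0$, the sharp constant is $4^{1-1/K}$ \cite{Wang}. When $z$
and $w$ both lie on the unit circle, the conjectured inequality follows from
Mori's extremal ring. For arbitrary pairs of points, Fehlmann and Vuorinen
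\cite{FV} proved that $M(K)\to1$ as $K\to1$, and Qiu \cite{Qiu} proved that
$M(K)\le46^{1-1/K}$. Further bounds are given in \cite{BV}. To our knowledge
the conjecture has remained open for every $K>1$. We prove it here.

\begin{theorem}[The main theorem]\label{main}
Let $K\ge1$ and $f\in Q_K$. Then
\begin{equation}\label{eq:main}
|f(z)-f(w)|\le16^{1-1/K}|z-w|^{1/K},\qquad z,w\in\overline\U .
\end{equation}
For no $K$ can the constant be reduced.
\end{theorem}

At small distances we solve the extremal problem completely. For $0<k<1$ let
$k'=\sqrt{1-k^2}$, let $\KK(k)$ be the complete elliptic integral of the first
kind, and let $\mu(k)=\frac\pi2\KK(k')/\KK(k)$. Define a decreasing bijection
$m:(0,2]\to[\pi/2,\infty)$ by
\[
m(2\sin\alpha)=\mu\bigl(\sin\tfrac\alpha2\bigr),\qquad 0<\alpha\le\pi/2 .
\]

\begin{theorem}\label{exact}
There is an absolute constant $\varepsilon_0>0$ such that
\[
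\omega_K(t)=m^{-1}\bigl(m(t)/K\bigr)
\qquad\text{for all }K\ge1\text{ and }0<t\le\varepsilon_0^K .
\]
The supremum defining $\omega_K(t)$ is attained at two points of the unit circle.
\end{theorem}

We do not compute $\varepsilon_0$, and we do not know whether the formula holds
whenever $m(t)/K\ge\pi/2$. Theorem~\ref{main} has no restriction on $|z-w|$.
It carries over to the domains considered in \cite{K,BM} as follows.

\begin{corollary}\label{cor}
Let $f$ be a $K$-q.c. mapping between Jordan domains $\Omega_1$ and $\Omega_2$
with $C^{1,\alpha}$ boundaries. Let $\phi_j:\U\to\Omega_j$ be conformal, with
$f(\phi_1(0))=\phi_2(0)$. Let $L_j$ and $l_j$ be the Lipschitz constants of
$\phi_j$ and $\phi_j^{-1}$. Then, for $z,w\in\Omega_1$,
\[
\frac{16^{1-K}}{l_2L_1^K}\,|z-w|^K\le|f(z)-f(w)|
\le16^{1-1/K}L_2\,l_1^{1/K}|z-w|^{1/K}.
\]
\end{corollary}

\begin{proof}[Proof of Corollary~\ref{cor}]
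The four constants are finite by Kellogg's theorem. Apply \eqref{eq:main} to
$\phi_2^{-1}\circ f\circ\phi_1\in Q_K$ and to its inverse.
\end{proof}

We describe the method. We join $f$ to the identity by a deformation that
preserves $\U$, and bound the speed of $\log|z-w|$ along it. The triangle
$0,z,w$ shows that this speed can exceed the conjectured value only if $z$ or
$w$ approaches the boundary quickly. The triangle $z,z^*,w$ shows that these
two motions cannot occur together.

Both triangle estimates are classical. Lemma~\ref{angle} is an infinitesimal
form of the angle distortion theorem of Agard and Gehring \cite{AG}, and
Lemma~\ref{mirror} is an infinitesimal form of Teichm\"uller's distortion
theorem. Deriving such estimates from the Schwarz lemma is also standard; see
\cite{Martin}. What is new is the way the two estimates are combined.

\section{Auxiliary results}

Let $\varrho$ be the density of the hyperbolic metric of curvature $-1$ on
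$X=\C\setminus\{0,1\}$. We use the inequality
$\varrho(\zeta)\ge\varrho(-|\zeta|)$ of Lehto, Virtanen and V\"ais\"al\"a
\cite{LVV}, and the formula
\begin{equation}\label{Lambda}
\Lambda(x):=\frac1{x\varrho(-x)}=\frac4\pi\KK(k)\KK(k'),
\qquad k^2=\frac{x}{1+x},\quad x>0
\end{equation}
(see \cite{SV}). In particular $\Lambda(1/x)=\Lambda(x)$. We also need the
following facts, for which see \cite[Ch.~II, \S2]{LV} and \cite{AVV}:
\begin{equation}\label{mu}
\log\frac1k<\mu(k)<\log\frac{2(1+k')}k,\qquad
\mu'(k)=-\frac{\pi^2}{4kk'^2\KK(k)^2},
\end{equation}
and $\mu(k)=\log(4/k)+o(1)$ as $k\to0$. By Gauss's formula, $\pi/(2\KK(k))$ is
the arithmetic-geometric mean of $1$ and $k'$, so it is at least $\sqrt{k'}$.
Since $\Lambda=8\pi^{-2}\KK(k)^2\mu(k)$, we get
\begin{equation}\label{upper}
\Lambda(x)\le\frac2{k'}\log\frac{2(1+k')}k .
\end{equation}

Fix $K>1$ and $f\in Q_K$, extended to $\C$ by reflection. After a rotation we
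may assume that $f(1)=1$. Let $\nu$ be the complex dilatation of $f$, and let
$\kappa=(K-1)/(K+1)$. For $|\lambda|<1$ let $F^\lambda$ be the q.c. mapping of
$\C$ that has dilatation $\lambda\nu/\kappa$ and fixes $0$ and $1$. By the
Ahlfors--Bers theorem \cite{AB}, $F^\lambda(z)$ is holomorphic in $\lambda$
for each $z$.

For real $\lambda$ the dilatation is symmetric with respect to the unit circle.
By uniqueness, $F^\lambda$ then commutes with $z\mapsto z^*$ and maps $\U$ onto
itself. Put
\[
f_\tau=F^{\tanh(\tau/2)},\qquad 0\le\tau\le\log K .
\]
Thus $f_0$ is the identity and $f_{\log K}=f$.

A \emph{moving point} is a curve $\tau\mapsto f_\tau(z)$, and a dot denotes
$d/d\tau$. The origin is a moving point. If $z$ is a nonzero moving point, then
so is $z^*$. At any given time, every point of $\C$ is the position of a moving
point.

\begin{lemma}\label{speed}
Let $g:\U\to X$ be holomorphic, and regard it as a function of $\tau$ through
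$\lambda=\tanh(\tau/2)$. Then
\[
\varrho(g)|\dot g|\le1,\qquad\Bigl|\frac d{d\tau}\log|g|\Bigr|\le\Lambda(|g|).
\]
This applies to $g=(z_1-z_3)/(z_2-z_3)$ for any three distinct moving points.
\end{lemma}

\begin{proof}
Since $d\tau=2\,d\lambda/(1-\lambda^2)$, the first inequality is the
Schwarz--Pick lemma. The second follows from $\varrho(g)\ge\varrho(-|g|)$. The
last statement holds because each $F^\lambda$ is injective.
\end{proof}

For two distinct nonzero moving points $z_1,z_2$ we write
\[
\Delta=|z_1-z_2|,\qquad r_j=|z_j|,\qquad\sigma=\frac{r_1+r_2}2 .
\]
For $t=2\sin\alpha$ with $0<\alpha\le\pi/2$, put $k=\sin(\alpha/2)$, so that
$t=4kk'$. Define
\begin{equation}\label{psi}
\psi(t)=\frac{\cos\alpha}2\,\Lambda\Bigl(\tan^2\frac\alpha2\Bigr)
=\frac2\pi(1-2k^2)\KK(k)\KK(k'),\qquad S(t)=\log\frac{16}t-\psi(t).
\end{equation}

\begin{lemma}\label{angle}
We have
\begin{equation}\label{T1}
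\frac{\dot\Delta}\Delta-\frac{\dot\sigma}\sigma\le\psi(\Delta/\sigma).
\end{equation}
Moreover $S(t)\ge\frac3{10}t^2$ for $0<t\le2$.
\end{lemma}

\begin{proof}
As functions of $\lambda$, the points $z_1,z_2$ have holomorphic square roots
$u,v$. The function $g=(u-v)^2/(u+v)^2$ omits $0,1,\infty$, because $uv\ne0$
and $u^2\ne v^2$. From
\[
\Delta=|u-v||u+v|,\qquad4\sigma=|u-v|^2+|u+v|^2
\]
we get $\Delta/\sigma=4\sqrt{|g|}/(1+|g|)$. Hence
\[
\frac d{d\tau}\log\frac\Delta\sigma
=\frac12\cdot\frac{1-|g|}{1+|g|}\cdot\frac d{d\tau}\log|g| .
\]
If $\Delta/\sigma=2\sin\alpha$, then $|g|$ or $1/|g|$ equals
$\tan^2(\alpha/2)$. So \eqref{T1} follows from Lemma~\ref{speed}.

To estimate $S$, put $p=k^2\le1/2$ and $\ell=\log(16/t)$. Then
\[
\log\frac{2(1+k')}k=\ell+\log k'+\log\frac{1+k'}2\le\ell-\frac34p,
\qquad\frac{1-2p}{k'}\le1-\frac32p .
\]
After squaring, the second inequality reduces to $p\le5/9$. By \eqref{upper},
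$\psi(t)\le(1-\frac32p)(\ell-\frac34p)$, that is,
\[
S(t)\ge p\Bigl(\frac32\ell+\frac34-\frac98p\Bigr).
\]
Now $t^2=16p(1-p)$, and so $\ell\ge\log4-\frac12\log p+\frac12p$. Therefore
\begin{align*}
\frac{S(t)-\frac3{10}t^2}p
&\ge3\log2-4.05+\frac34\,(5.9\,p-\log p)\\
&\ge3\log2-4.05+\frac34\,(1+\log5.9)>0.1 .\qedhere
\end{align*}
\end{proof}

The next lemma concerns the motion of a point towards the boundary. For $0<r<1$
and $x>0$ put
\[
b=\frac1r-r,\qquad c=\frac{1+r^2}{1-r^2},\qquad
\Xi(x)=\Lambda(x)-\log\frac{16}x .
\]
If $|z|=r$, then $b=|z^*-z|$. Near the unit circle this is asymptotic to twice
the distance from $z$ to the circle. Along the deformation,
$\dot b/b=-c\,\dot r/r$.

\begin{lemma}\label{mirror}
Let $z_1,z_2$ be distinct moving points in $\U\setminus\{0\}$, and let $r$ be
either $r_1$ or $r_2$. Then
\begin{equation}\label{T2}
\frac{\dot\Delta}\Delta+c\,\frac{\dot r}r
\le\log\frac{16}\Delta+\log b+\Xi(\Delta/b).
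\end{equation}
\end{lemma}

\begin{proof}
Say $r=r_1$. Apply Lemma~\ref{speed} to $g=(z_2-z_1)/(z_1^*-z_1)$, for which
$|g|=\Delta/b$. The right side of \eqref{T2} is $\Lambda(\Delta/b)$.
\end{proof}

\begin{lemma}\label{Xi}
For all $x>0$,
\[
\Xi(x)\le2x^{4/5}\qquad\text{and}\qquad\Xi(x)\le\log(3+4x^2).
\]
\end{lemma}

\begin{proof}
Suppose first that $x\le1$. Put $y=\sqrt{1+x}$ and $\ell=\log(16/x)>1$. By
\eqref{upper},
\[
\Lambda(x)\le y\Bigl(\ell+2\log\frac{1+y}2\Bigr)\le y(\ell+y-1).
\]
Consequently
\begin{equation}\label{eps}
\Xi(x)\le(y-1)(\ell+y)=x\,\frac{\ell+y}{1+y}\le\frac x2\log\frac{16e}x .
\end{equation}
The inequality $\log s\le\frac45s+\log\frac54-1$, with $s=x^{-1/5}$, gives
\[
\log\frac{16e}x\le4x^{-1/5}+\log16+5\log\frac54-4<4x^{-1/5}.
\]
This proves the first bound.

Since $x\log(e/x)\le1$, \eqref{eps} also gives $\Xi(x)\le\frac12+x\log4$. The
function $\log(3+4x^2)-x\log4$ is decreasing, because
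$8x/(3+4x^2)\le2/\sqrt3<\log4$. Its value at $x=1$ is $\log\frac74>\frac12$.
This proves the second bound.

Now let $x\ge1$. Then $\Xi(x)=2\log x+\Xi(1/x)$, and so
\[
\Xi(x)\le\log(3x^2+4)\le\log(3+4x^2).
\]
Furthermore $\Xi(1/x)\le\frac12+\log4<1.9$, whereas the minimum of
$2x^{4/5}-2\log x$ is $\frac52(1-\log\frac54)>1.9$.
\end{proof}

\begin{lemma}\label{key}
For $0<r<1$ put
\[
H(r)=c\log\frac1r-\log b,\qquad
q(r)=\frac{3cb^2}{5r(1+r)}=\frac{3(1-r)(1+r^2)}{5r^3}.
\]
Then $H$ is positive and increasing, and
\begin{equation}\label{eq:key}
\Xi(x)\le H(r)+q(r)x^2,\qquad x>0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $n=r^2/(1-r^2)$. Then $c=1+2n$, and
\[
H=\log(1+n)+n\log\Bigl(1+\frac1n\Bigr)=\log n+(n+1)\log\Bigl(1+\frac1n\Bigr).
\]
This is positive, and its derivative in $n$ is $\log(1+1/n)>0$.

\emph{The case $n\le1$.} Maximizing $2x^{4/5}-qx^2$ over $x$, and using
$(1+r)/(1+r^2)\le(1+\sqrt2)/2$, we obtain from Lemma~\ref{Xi}
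\begin{align*}
\Xi(x)-qx^2&\le\frac65\Bigl(\frac4{5q}\Bigr)^{2/3}
=\frac65\Bigl(\frac{4(1+r)}{3(1+r^2)}\Bigr)^{2/3}(1-r^2)^{1/3}\,n\\
&\le1.65\Bigl(1-\frac{r^2}3\Bigr)n=\bigl(1.375+0.275(1-2r^2)\bigr)n .
\end{align*}
On the other hand $\log(1+n)\ge n\log2$ and $1+1/n=r^{-2}$, so
\[
H\ge n\log\frac2{r^2}\ge\bigl(\log4+(1-2r^2)\bigr)n .
\]
Since $2r^2\le1$ and $\log4>1.375$, \eqref{eq:key} follows.

\emph{The case $n\ge1$.} We have
$nq=\frac35(1+r^2)/(r+r^2)\ge\frac35$. Use $\log s\le\log N-1+s/N$ with
$s=3+4x^2$ and $N=20n/3$. By Lemma~\ref{Xi},
\[
\Xi(x)\le\log n+\log\frac{20}3-1+\frac9{20n}+qx^2 .
\]
With $s=1/n\in(0,1]$, it remains to check that
\[
\log\frac{20}3-1+\frac9{20}s\le\Bigl(1+\frac1s\Bigr)\log(1+s)
=\int_0^1\frac{1+s}{1+\theta s}\,d\theta .
\]
The left side is linear in $s$ and the integral is concave in $s$, so it is
enough to check the endpoints. At $s=0$ the left side is less than $0.9$ and
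the integral equals $1$. At $s=1$ the left side is less than $1.35$ and the
integral equals $\log4>1.38$.
\end{proof}

Finally we recall the classical extremal example.

\begin{lemma}\label{example}
If $0<t\le2$ and $m(t)/K\ge\pi/2$, then there are $f\in Q_K$ and points $z,w$
on the unit circle with $|z-w|=t$ and $|f(z)-f(w)|=m^{-1}(m(t)/K)$.
\end{lemma}

\begin{proof}
Write $t=2\sin\alpha$ and $m^{-1}(m(t)/K)=2\sin\alpha'$, with
$\alpha,\alpha'\in(0,\pi/2]$. Regard the upper half-disk $D$ as a quadrilateral
with vertices $-1,0,1,e^{i\alpha}$. The mapping $(z+1/z)/2$ takes $D$ onto a
half-plane. It takes the arc from $1$ to $e^{i\alpha}$ onto $[\cos\alpha,1]$,
and the radius $[-1,0]$ onto $[-\infty,-1]$. By the formula for the modulus of
the Teichm\"uller ring \cite[Ch.~II, \S1]{LV}, the extremal distance between
these two sides is $\frac2\pi\mu(\sin\frac\alpha2)$.

Replacing $\alpha$ by $\alpha'$ divides this number by $K$. Map the two
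quadrilaterals conformally onto rectangles and join them by an affine mapping.
This gives a $K$-q.c. mapping of $D$ onto itself that fixes $-1,0,1$ and sends
$e^{i\alpha}$ to $e^{i\alpha'}$. Reflect it in the real axis, and take
$z=e^{i\alpha}$, $w=e^{-i\alpha}$.
\end{proof}

\section{The proof of the main theorem}

Throughout this section, $z_1$ and $z_2$ are distinct moving points in
$\U\setminus\{0\}$. Theorem~\ref{main} rests on the following differential
inequality.

\begin{lemma}\label{step}
At every time $\tau$,
\[
\frac{\dot\Delta}\Delta\le\log\frac{16}\Delta .
\]
\end{lemma}

\begin{proof}
Suppose that $\dot\Delta/\Delta>\log(16/\Delta)$ at some time. By
Lemma~\ref{angle},
\[
\frac{\dot r_1+\dot r_2}2=\dot\sigma
>\sigma\log\frac1\sigma+\sigma S(\Delta/\sigma)
\ge\sigma\log\frac1\sigma+\frac{3\Delta^2}{10\sigma}.
\]
The function $r\log(1/r)$ is concave. Hence one of the two radii, call it $r$,
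satisfies
\begin{equation}\label{out}
\dot r>r\log\frac1r+\frac{3\Delta^2}{10\sigma}
\ge r\log\frac1r+\frac{3\Delta^2}{5(1+r)} .
\end{equation}
Here we used $\sigma\le(1+r)/2$. Insert \eqref{out} and our assumption into
\eqref{T2}. With $x=\Delta/b$ we obtain
\[
\Xi(x)>c\log\frac1r-\log b+\frac{3c\Delta^2}{5r(1+r)}=H(r)+q(r)x^2 .
\]
This contradicts Lemma~\ref{key}.
\end{proof}

\begin{proof}[{\bf Completion of the proof of Theorem~\ref{main}}]
If $K=1$, then $f$ is a rotation. Let $K>1$. By continuity it suffices to
consider distinct $z,w\in\U\setminus\{0\}$. Put $z_1=f_\tau(z)$,
$z_2=f_\tau(w)$ and $L=\log(16/\Delta)$. Lemma~\ref{step} says that
$\dot L\ge-L$, so
\begin{equation}\label{integrated}
L(\tau)\ge e^{-\tau}L(0).
\end{equation}
For $\tau=\log K$ this reads
\[
\log\frac{16}{|f(z)-f(w)|}\ge\frac1K\log\frac{16}{|z-w|},
\]
which is \eqref{eq:main}.

As $t\to0$ we have $m(t)=\log(16/t)+o(1)$, and therefore
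\[
m^{-1}(m(t)/K)=(1+o(1))\,16^{1-1/K}t^{1/K}.
\]
By Lemma~\ref{example}, the constant is best possible.
\end{proof}

For Theorem~\ref{exact} we sharpen Lemma~\ref{step} when $\Delta$ is small.

\begin{lemma}\label{small}
There is an absolute constant $\Delta_0\in(0,1)$ such that
$\dot\Delta\le\Delta\psi(\Delta)$ whenever $\Delta\le\Delta_0$.
\end{lemma}

\begin{proof}
Suppose that at some time
\begin{equation}\label{contra}
\frac{\dot\Delta}\Delta>\psi(\Delta)=\log\frac{16}\Delta-S(\Delta).
\end{equation}
We derive a contradiction when $\Delta$ is small enough. The symbols $O$ and
$o$ refer to $\Delta\to0$, and are uniform in $K$, $f$, the time and the points.

Recall that $\KK(k)=\frac\pi2(1+\frac14k^2+\cdots)$, and that
$\KK(k')-\frac2\pi\KK(k)\log\frac4k$ is an analytic function of $k^2$ vanishing
at $0$. By \eqref{psi},
\[
S(t)=t^2\Bigl(A(t^2)\log\frac1t+B(t^2)\Bigr),
\]
where $A$ and $B$ are analytic near $0$ and $A(0)=3/32$. Thus $S(t)/t^{3/2}$
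increases on some interval $(0,t_0]$, and $G(t):=t\psi(t)$ satisfies
$G'(t)=\log(1/t)+O(1)$ near $0$. For $t\ge t_0$ we have
$S(t)\ge\frac3{10}t_0^2$. It follows that, for small $\Delta$,
\begin{equation}\label{Smono}
S(\Delta/\sigma)\ge S(\Delta),\qquad\text{and}\qquad
S(\Delta/\sigma)\ge8S(\Delta)\ \text{ if }\sigma\le1/4 .
\end{equation}

\emph{Step 1: both points are within $8\Delta^2$ of the circle.}
By \eqref{T1}, \eqref{contra} and \eqref{Smono},
\begin{equation}\label{sig}
\dot\sigma>\sigma\log\frac1\sigma+\sigma\bigl(S(\Delta/\sigma)-S(\Delta)\bigr)>0 .
\end{equation}
By \eqref{T2} and \eqref{contra}, each of the two radii satisfies
\begin{equation}\label{each}
c\,\frac{\dot r}r<\Xi(x)+\log b+S(\Delta),\qquad x=\Delta/b .
\end{equation}
Using concavity as in Lemma~\ref{step}, we conclude that for one of them
\begin{equation}\label{one}
\Xi(x)>H(r)+\frac{c\sigma}r\bigl(S(\Delta/\sigma)-S(\Delta)\bigr)-S(\Delta).
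\end{equation}

Suppose that $\sigma\le1/4$. Since $c\sigma/r\ge1/2$, \eqref{one} and
\eqref{Smono} give
\[
\Xi(x)-H(r)>\frac{c\sigma}r\bigl(S(\Delta/\sigma)-3S(\Delta)\bigr)
\ge\frac58\cdot\frac{3c\Delta^2}{10r\sigma}\ge\frac{3c\Delta^2}{4r}\ge q(r)x^2 ,
\]
contrary to Lemma~\ref{key}.

So $\sigma>1/4$, and $r\ge\sigma-\Delta/2\ge1/5$. Now \eqref{one} gives
$2x^{4/5}\ge\Xi(x)>H(1/5)-o(1)$. Hence $b=O(\Delta)$, and both distances
$d_j=1-r_j$ are $O(\Delta)$.

Write $b_j,c_j$ for the values of $b,c$ at $r_j$. Apply \eqref{each},
Lemma~\ref{Xi} and $\log s\le s-1$:
\[
\dot r_j<\frac{r_j}{c_j}
\Bigl(\log\Bigl(3b_j+\frac{4\Delta^2}{b_j}\Bigr)+S(\Delta)\Bigr)
\le\frac{r_j}{c_j}\Bigl(\frac{4\Delta^2}{b_j}-1+o(1)\Bigr)
\le2\Delta^2-\frac{d_j}2 .
\]
Here we used $r_j/(c_jb_j)\le1/2$ and $r_j/c_j\sim d_j$. Since $\dot\sigma>0$,
\begin{equation}\label{close}
d:=d_1+d_2\le8\Delta^2 .
\end{equation}

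\emph{Step 2: comparison with two boundary points.}
Put $y_j=\dot r_j/r_j$. Lemma~\ref{speed}, applied to
$(z_j^*-z_j)/z_j^*=1-r_j^2$, shows that $\dot r_j=O(d\log(1/d))$. Together
with \eqref{sig} this gives
\begin{equation}\label{ysum}
y_1+y_2=2\dot\sigma+O\bigl(d^2\log(1/d)\bigr)\ge-o(d).
\end{equation}
Let $\theta\in(0,\pi)$ be the angle between $z_1$ and $z_2$ seen from the
origin, and let $P=2\sin(\theta/2)$. Then
\begin{equation}\label{cosine}
\Delta^2=(r_1-r_2)^2+r_1r_2P^2 .
\end{equation}
By \eqref{close}, $P=\Delta(1+O(d))$.

At the given time, turn $z_j/r_j$ towards the other point through the angle
$\beta_j=\arctan(1/c_j)\sim d_j$. Let $a_j$ be the moving point in this
position. It remains on the unit circle. At nearby times, let $\beta_j$ still
denote the angle between $z_j$ and $a_j$. Then
\[
g_j=\frac{a_j-z_j}{z_j^*-z_j}=\frac{e^{\pm i\beta_j}-r_j}{b_j}.
\]
At the given time $g_j=(1\pm i)/2+o(1)$, so $\dot g_j=O(1)$ by
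Lemma~\ref{speed}. Taking the logarithmic derivative of
$|\operatorname{Im}g_j|=\sin\beta_j/b_j$, we find
$\dot\beta_j\cot\beta_j+c_jy_j=O(1)$. Since $\cot\beta_j=c_j$, this means that
\[
\dot\beta_j=-y_j+O(d).
\]

The angle between $a_1$ and $a_2$ is $\theta_0=\theta-\beta_1-\beta_2>0$. Hence
\begin{equation}\label{theta}
\dot\theta=\dot\theta_0-(y_1+y_2)+O(d),
\end{equation}
and
\[
P_0:=|a_1-a_2|=2\sin(\theta_0/2)=\Delta-(1+o(1))d .
\]
Inequality \eqref{T1} for the pair $a_1,a_2$ reads
$\dot\theta_0\cos(\theta_0/2)\le G(P_0)$. As $G(P_0)>0$ and $\theta>\theta_0$,
it follows that $\dot\theta_0\cos(\theta/2)\le G(P_0)$.

Now differentiate \eqref{cosine}:
\[
\dot\Delta=\frac{(r_1-r_2)(\dot r_1-\dot r_2)}\Delta
+\frac{r_1r_2P^2}{2\Delta}(y_1+y_2)
+\frac{r_1r_2P}\Delta\,\dot\theta\cos\frac\theta2 .
\]
The first term is $O(d^2\log(1/d)/\Delta)$, which is $o(d)$ by \eqref{close}.
After substituting \eqref{theta}, the total coefficient of $y_1+y_2$ is
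$-1+o(1)$. By \eqref{ysum}, these terms contribute at most $o(d)$. Finally
$r_1r_2P/\Delta=1+O(d)$. Therefore
\[
\dot\Delta\le G(P_0)+O(d)=G(\Delta)-(1+o(1))\,d\log\frac1\Delta+O(d).
\]
Since $d>0$, the right side is less than $G(\Delta)$ when $\Delta$ is small.
This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{exact}}]
Let $\varepsilon_0=\Delta_0/16$ and $0<t\le\varepsilon_0^K$. We may assume that
$K>1$. By \eqref{mu}, $m(t)\ge\log(1/t)\ge K\pi/2$. So Lemma~\ref{example}
gives $\omega_K(t)\ge m^{-1}(m(t)/K)$, with this value taken at two boundary
points.

For the opposite inequality it suffices, by continuity, to consider distinct
$z,w\in\U\setminus\{0\}$ with $|z-w|\le t$. By \eqref{integrated},
$\Delta\le16\,t^{1/K}\le\Delta_0$ for $0\le\tau\le\log K$. Thus
Lemma~\ref{small} applies along the whole deformation.

For $s=4kk'<2$ we have $d\log s/d\log k=(1-2k^2)/k'^2$. So \eqref{mu} and
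\eqref{psi} give
\[
-s\,m'(s)\,\psi(s)=\frac{\pi^2}{4(1-2k^2)\KK(k)^2}\cdot
\frac2\pi(1-2k^2)\KK(k)\KK(k')=m(s).
\]
Since $m'<0$, Lemma~\ref{small} yields
$\frac d{d\tau}m(\Delta)\ge-m(\Delta)$. Integrating from $0$ to $\log K$, we
obtain
\[
m(|f(z)-f(w)|)\ge\frac{m(|z-w|)}K\ge\frac{m(t)}K ,
\]
and the theorem follows because $m$ is decreasing.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AG} Agard, S. B.; Gehring, F. W.
\emph{Angles and quasiconformal mappings},
Proc. London Math. Soc. (3) \textbf{14A} (1965), 1--21.

\bibitem{AB} Ahlfors, L.; Bers, L.
\emph{Riemann's mapping theorem for variable metrics},
Ann. of Math. (2) \textbf{72} (1960), 385--404.

\bibitem{AVV} Anderson, G. D.; Vamanamurthy, M. K.; Vuorinen, M.
\emph{Conformal invariants, inequalities, and quasiconformal maps},
Wiley, New York, 1997.

\bibitem{BV} Bhayo, B. A.; Vuorinen, M.
\emph{On Mori's theorem for quasiconformal maps in the $n$-space},
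Trans. Amer. Math. Soc. \textbf{363} (2011), 5703--5719.

\bibitem{BM} Bo\v zin, V.; Mateljevi\'c, M.
\emph{Quasiconformal and HQC mappings between Lyapunov Jordan domains},
arXiv:1805.04313.

\bibitem{FV} Fehlmann, R.; Vuorinen, M.
\emph{Mori's theorem for $n$-dimensional quasiconformal mappings},
Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{13} (1988), 111--124.

\bibitem{Kmz} Kalaj, D.
\emph{Quasiconformal and harmonic mappings between Jordan domains},
Math. Z. \textbf{260} (2008), 237--252.

\bibitem{K} Kalaj, D.
\emph{Harmonic mappings and distance function}, arXiv:1011.3012.

\bibitem{KZ} Kalaj, D.; Zhu, J.-F.
\emph{A Lewy theorem for harmonic quasiregular mappings in three-space},
arXiv:2607.04720.

\bibitem{LV} Lehto, O.; Virtanen, K. I.
\emph{Quasiconformal mappings in the plane}, 2nd ed., Springer, 1973.

\bibitem{LVV} Lehto, O.; Virtanen, K. I.; V\"ais\"al\"a, J.
\emph{Contributions to the distortion theory of quasiconformal mappings},
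Ann. Acad. Sci. Fenn. Ser. A I \textbf{273} (1959), 1--14.

\bibitem{Martin} Martin, G. J.
\emph{The distortion theorem for quasiconformal mappings, Schottky's theorem
and holomorphic motions}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1095--1103.

\bibitem{Mori} Mori, A.
\emph{On an absolute constant in the theory of quasi-conformal mappings},
J. Math. Soc. Japan \textbf{8} (1956), 156--166.

\bibitem{MP} Pavlovi\'c, M.
\emph{Boundary correspondence under harmonic quasiconformal homeomorphisms of
the unit disk}, Ann. Acad. Sci. Fenn. Math. \textbf{27} (2002), 365--372.

\bibitem{Qiu} Qiu, S.-L.
\emph{On Mori's theorem in quasiconformal theory},
Acta Math. Sinica (N.S.) \textbf{13} (1997), 35--44.

\bibitem{SV} Solynin, A. Yu.; Vuorinen, M.
\emph{Estimates for the hyperbolic metric of the punctured plane and
applications}, Israel J. Math. \textbf{124} (2001), 29--60.

\bibitem{Wang} Wang, C.
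\emph{A sharp form of Mori's theorem on Q-mappings},
Kexue Jilu \textbf{4} (1960), 334--337.

\end{thebibliography}
\end{document}
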